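\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb{E}\,}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fa}{\mathfrak{a}}
\allowdisplaybreaks

\begin{document}
\title{Last-passage percolation at the critical tail index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two-dimensional last-passage percolation with i.i.d.\ weights whose tail is asymptotic to $z^{-2}$. This is the boundary case excluded from the limit theorem of Hambly and Martin. We show that the passage time to $(nx,ny)$ is asymptotic to a universal constant times $\sqrt{xy}\,n(\log n)^{3/4}$. On the diagonal its fluctuations have order $n(\log n)^{-1/4}$ and converge in distribution. The limit is the renormalised value of a Poisson variational problem, which we construct. The convergence holds jointly for endpoints at distances of order $n(\log n)^{-1/2}$ from the diagonal, giving a critical analogue of the Airy process.
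\end{abstract}

\section{Introduction}

In directed last-passage percolation, the tail of the weight distribution governs the growth and the fluctuations of the passage time $T^{(n)}$ across an $n\times n$ square. Suppose the tail is regularly varying with index $\alpha\in(0,2)$. Hambly and Martin \cite{HM} proved that $T^{(n)}$, divided by the typical size of the largest weight, converges in distribution to the passage time of a continuous model. In this range a bounded number of weights supplies almost all of $T^{(n)}$. At $\alpha=2$ all scales of weights contribute, and the theorem breaks down.

Two recent papers treat tails asymptotic to $z^{-2}$. Ganguly, Ginsburg and Nam \cite{GGN} obtained a lower bound of order $n(\log n)^{3/4}/\log\log n$. They showed that the fluctuations are at most of order $n$, and predicted that they are smaller by a polylogarithmic factor. Baslingker, Spivak and Vir\'ag \cite{BSV} then determined the order of the mean:
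\begin{equation}\label{BSV}
c\,n(\log n)^{3/4}\le \EE T^{(n)}\le C\,n(\log n)^{3/4},\qquad n\ge2 .
\end{equation}

Here we prove a full limit theorem for these tails. We identify the constant in (\ref{BSV}) and the limit shape, and we find the order and the asymptotic distribution of the fluctuations. Apart from classical tools, the only result we import is (\ref{BSV}).

In our continuous model a path collects Poisson weights and pays its Dirichlet energy. Models of this kind were studied by Bakhtin, Cator and Khanin \cite{BCK}, who exploited their shear invariance, and by Berger and Torri \cite{BT}, who treated $\alpha\in(1/2,2)$. They are also the main tool of \cite{BSV}. At $\alpha=2$ the value is infinite, and we show that it can be renormalised. There is a parallel theory for curves in a Gaussian potential \cite{OPW,OP}; the possibility of such a renormalisation is raised for that setting in \cite{OP}. Cheng, Otto and Palmieri \cite{COP} obtained the exact constant in a $(\log L)^{3/4}$ law for a white-noise isoperimetric problem, through a recursion of the same form as (\ref{recursion}) below.

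The proof has two main ingredients. The first is that the mean passage time across a rectangle depends, up to a small error, only on its area. The second is a comparison theorem: two models which share their large weights differ, asymptotically, by a deterministic multiple of the elapsed time. We prove it by repeatedly narrowing the gap between an upper and a lower bound, forcing the optimal path through stretches on which one of the bounds is not sharp. This plan is modelled on the proof by Gwynne and Miller \cite{GM} of uniqueness of the Liouville quantum gravity metric. Here the forcing is done by inserting two heavy weights.

In Section \ref{main} we define the models and state the results. Section \ref{conv} deduces them from two propositions. Estimates for the continuous and discrete models are given in Sections \ref{parab} and \ref{area}, and are used in Section \ref{small} to describe the effect of the small weights. The comparison theorem is proved in Section \ref{comp}. Section \ref{other} records the cases which we do not treat.

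\section{Main results}\label{main}

\subsection{Definition of the discrete problem}

Let $X(i,j)$, $(i,j)\in\ZZ^2$, be i.i.d.\ non-negative weights with
\begin{equation}\label{tail}
\PP(X>z)\sim z^{-2}\qquad\text{as }z\to\infty .
\end{equation}
A tail asymptotic to $Az^{-2}$ reduces to this case on dividing by $\sqrt A$. We assume neither continuity nor a rate of convergence in (\ref{tail}). Let $T(a,b)$ be the largest total weight of a path from $(1,1)$ to $(a,b)$ with steps $(1,0)$ and $(0,1)$, and put $T^{(n)}=T(n,n)$.

\subsection{Continuous model}

Let $\Pi$ be a Poisson process on $\RR^2\times(0,\infty)$ with intensity $dt\,dx\,2z^{-3}dz$. We call $t$ time and $z$ weight. A pair $p=(t,x)$, $q=(t',x')$ with $t<t'$ has \emph{duration} $s=t'-t$ and \emph{slope} $v=(x'-x)/s$. A \emph{path} from $p$ to $q$ is the graph of a continuous piecewise linear function $\pi$ joining them, and its \emph{energy} is $\int\dot\pi^2$. Weights at the endpoints of a path are never counted. For $\theta>0$ define
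\[
\cL_\theta(p,q)=\sup_\pi\Big\{\sum_{(r,z)\in\Pi:\ r\in\pi,\ z>\theta}z-\frac12\int\dot\pi^2\Big\}.
\]
Write $\zero=(0,0)$, $\one=(1,0)$ and $m(\theta)=\EE\cL_\theta(\zero,\one)$.

\begin{theorem}\label{thmA}
The limit $\lambda=\lim_{\theta\downarrow0}m(\theta)/\log(1/\theta)$ exists and lies in $(0,\infty)$. For every pair $p,q$, the limit
\[
\cL(p,q)=\lim_{\theta\downarrow0}\big[\cL_\theta(p,q)-s\,m(\theta)\big]
\]
exists in $L^1$. The variable $\cT=\cL(\zero,\one)$ has mean zero and satisfies $\PP(\cT\ge y)\ge cy^{-3/2}$ for large $y$. Moreover $\cL(p,q)$ has the distribution of $s\cT+\lambda s\log s-sv^2/2$.
\end{theorem}

\subsection{Convergence results}

Put $\beta_n=(\frac{\lambda}{3}\log n)^{1/4}$.

\begin{theorem}\label{thmB}
Assume (\ref{tail}). As $n\to\infty$, for all $x,y>0$,
\begin{equation}\label{shape}
\frac{T(\lceil nx\rceil,\lceil ny\rceil)}{n\beta_n^{3}}\to4\sqrt{xy}\quad\text{in }L^1,
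\end{equation}
and
\begin{equation}\label{limitlaw}
\frac{\beta_n}{n}\big(T^{(n)}-\EE T^{(n)}\big)\to\cT\quad\text{in distribution.}
\end{equation}
\end{theorem}

Neither $\lambda$ nor the law of $\cT$ depends on the weight distribution.

\subsection{The last-passage field and a critical Airy process}

For $t>0$ and $x\in\RR$ let
\[
T^{(n)}[t,x]=T\Big(\Big\lceil nt+\frac{nx}{2\beta_n^2}\Big\rceil,\Big\lceil nt-\frac{nx}{2\beta_n^2}\Big\rceil\Big).
\]

\begin{theorem}\label{thmC}
The finite-dimensional distributions of $\frac{\beta_n}{n}\big(T^{(n)}[t,x]-t\,\EE T^{(n)}\big)$ converge to those of $\cL(\zero,(t,x))$. The process $x\mapsto\cL(\zero,(1,x))+x^2/2$ is stationary.
\end{theorem}

\section{Convergence of the passage times}\label{conv}

\subsection{Rescaled models}

Set
\[
c_n=\EE T^{(n)}/n,\qquad \sigma=(4/c_n)^{1/3},\qquad \delta=\sigma^2/2,
\]
so that $c_n/\sigma=\delta^{-2}$. Place the \emph{site} $(i,j)$ at the point $\big(\frac{i+j}{2n},\frac{i-j}{2n\delta}\big)$ and give it the weight $\omega=X(i,j)/(n\sigma)$. The area per site is $\fa=(n\sigma)^{-2}$. Hence $\PP(\omega>z)\le C\fa z^{-2}$ for all $z$, and $\PP(\omega>z)\sim\fa z^{-2}$ uniformly in $z\ge n^{-1/2}$.

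Fix $t_*\ge2$; all durations will be at most $t_*$. Constants $c,C$, including those in exponents, depend only on $t_*$ and the law of $X$, and may change from line to line. We use a large real parameter $N\le N_n:=(\log n)^{10^{-5}}$, and put
\[
\eta=\exp(-N^{20}),\qquad V=N^{1000},\qquad \epsilon=V^{-3}.
\]
All estimates are for $N$ sufficiently large, uniformly in $n$. An event has \emph{overwhelming probability} (w.o.p.) if it fails with probability at most $\exp(-cN^{50})$. This property survives intersections of $\exp(CN^{40})$ events. Note also that $\exp(N^{50})=n^{o(1)}$.

By a \emph{model} $G$ we mean one of the following. In both cases $G(p,q)$ is the maximal value of an \emph{admissible} path from $p$ to $q$, that is, one with $|\dot\pi|\le V_*$.
\begin{itemize}
\item The \emph{lattice model}, used only with $N=N_n$. Here $V_*=1/\delta$, and the value of a path is the sum of the weights of its sites. By (\ref{BSV}), $\sigma\asymp V^{-25}$ and $\delta\asymp V^{-50}$, while $\log n=V^{100}$. We assign this model the \emph{stiffness} $\kappa=1$.
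\item A \emph{parabolic model}, with cutoff $\theta\in[\exp(-N^{40}),\eta]$, stiffness $\kappa\in[1/2,2]$ and $V_*\in[4V,V^{100}]$. The value of a path is the sum of those weights on it which exceed $\theta$, minus $\kappa/2$ times its energy.
\end{itemize}
Apart from its two corner weights, the lattice model is the original problem. A pair $p,q$ is admissible if $|v|\le V_*$. By translation invariance we may work in the window $[-1,t_*+1]\times[-V^{101},V^{101}]$, and statements about all pairs or all paths refer to this window.

Let $P_N$ be the parabolic model with $\theta=\eta$, $\kappa=1$ and $V_*=8V$. Let $\hat P_N$ be defined in the same way from $\Pi$.

\begin{proposition}\label{propA}
If $|v|\le V$ then $\EE|\cL_\eta(p,q)-\hat P_N(p,q)|\le N^{-3}s$. For finitely many fixed values of $N$, and pairs of sites converging to fixed pairs of points, the variables $P_N(p,q)$ are uniformly integrable and converge jointly in distribution to the $\hat P_N(p,q)$ as $n\to\infty$.
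\end{proposition}

\begin{proposition}\label{propB}
Let $G$ be a model with $\kappa=1$ and $V_*\ge8V$. There is a number $b$ such that
\[
\EE|G(p,q)-P_N(p,q)-bs|\le C/N
\]
for all pairs of sites with $\eta^{1/2}\le s\le t_*$ and $|v|\le N$.
\end{proposition}

\subsection{Proof of Theorems \ref{thmA}--\ref{thmC}}

Write $\bar G(p,q)=G(p,q)-s\,\EE G(\zero,\one)$. The pair $\zero,\one$ determines $b$ to within $C/N$, so Proposition \ref{propB} says that
\begin{equation}\label{tele}
\EE|\bar G(p,q)-\bar P_N(p,q)|\le C/N .
\end{equation}
If $N\le N'\le N^2$, then $P_{N'}$ is a parabolic model for the parameter $N$. Summing along $N,N^2,N^4,\dots$ extends (\ref{tele}) to $G=P_{N'}$ for all $N\le N'\le N_n$. It also extends it to the lattice model, for every $N\le N_n$.

Take $G=P_{N'}$ and let $n\to\infty$. By Proposition \ref{propA}, $\cL_\theta(p,q)-s\,m(\theta)$ is Cauchy in $L^1$, so $\cL$ exists. Next take $G$ to be the lattice model, and let first $n$ and then $N$ tend to infinity. We have $\EE G(\zero,\one)=c_n/\sigma+O(n^{-1/2})$, by (\ref{delete}) below. Therefore, for sites $q_n=(t_n,x_n)\to q$,
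\begin{equation}\label{mainconv}
G(\zero,q_n)-t_nc_n/\sigma\to\cL(\zero,q),
\end{equation}
jointly in distribution and with convergence of the means.

The law of $\Pi$ is preserved by the shears $(t,x)\mapsto(t,x+vt)$, and by multiplication of $t,x,z$ by a common factor. The shears give the stationarity in Theorem \ref{thmC}. Together these symmetries give
\begin{equation}\label{scaling}
\cL_\theta(p,q)\stackrel{d}{=}s\,\cL_{\theta/s}(\zero,\one)-sv^2/2 .
\end{equation}
Thus $m(\theta/s)-m(\theta)$ converges as $\theta\downarrow0$. The limit is non-decreasing in $s$ and additive in $\log s$, so it equals $\lambda\log s$ for some $\lambda\in[0,\infty)$. It follows that $m(\theta)/\log(1/\theta)\to\lambda$, and that $\cL(p,q)$ has the stated distribution.

Taking means in (\ref{mainconv}) shows that, if $n'/n\to s\in[1,2]$,
\begin{equation}\label{recursion}
c_{n'}-c_n=(4/c_n)^{1/3}\big(\lambda\log s+o(1)\big).
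\end{equation}
Hence $c_{2n}^{4/3}-c_n^{4/3}\to\frac13 4^{4/3}\lambda\log2$. Summing along powers of two and interpolating with (\ref{recursion}), we get $c_n^{4/3}/\log n\to\frac13 4^{4/3}\lambda$. By (\ref{BSV}), $\lambda>0$. So $c_n\sim4\beta_n^3$, $\sigma\sim1/\beta_n$ and $\delta\sim1/(2\beta_n^2)$. Now (\ref{mainconv}) gives (\ref{limitlaw}) and Theorem \ref{thmC}.

In (\ref{shape}) the means converge by Lemma \ref{boost} below. By (\ref{above}), discarding the weights above $n/\log n$ changes the passage time by $O(n\log\log n)$ in $L^1$. By the Efron--Stein inequality, the variance of what remains is at most $n/\log n$ times its mean, hence $O(n^2)$. This proves (\ref{shape}).

Finally, for large $y$ let $S=[\frac14,\frac34]\times[-\sqrt y,\sqrt y]\times(5y,\infty)$, which has intensity of order $y^{-3/2}$. For $r=(t,x)$ with $t\in[\frac14,\frac34]$, (\ref{scaling}) shows that
\[
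\cL_\theta(\zero,r)+\cL_\theta(r,\one)-m(\theta)+\frac{x^2}{2t(1-t)}
\]
is bounded in $L^1$, uniformly in $r$ and small $\theta$. On $S$ the last term is at most $8y/3$. Apply the Mecke formula on the event that $S$ contains exactly one point, and use paths through that point. This gives $\PP(\cL_\theta(\zero,\one)-m(\theta)\ge y)\ge cy^{-3/2}$, and we let $\theta\downarrow0$.\qed

\section{Estimates for the parabolic models}\label{parab}

The energy of a path \emph{relative to} $v$ is $E=\int(\dot\pi-v)^2$. It does not increase if the path is replaced by the polygon through some of its points. If $v$ is the slope between the endpoints, then the energy equals $sv^2+E$.

We start with a first-moment bound of the kind used in \cite{BT}. Consider a Poisson process of intensity $dt\,dx\,\nu(dz)$, where $\nu(z,\infty)\le Cz^{-2}$. Suppose a path from a given point has duration at most $s$ and relative energy at most $E$, and contains $k$ points of weight above $z$. The increments $(t_i,x_i)$ between these points satisfy $\sum_i[t_i/s+(x_i-vt_i)^2/(t_iE)]\le2$, and
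\begin{equation}\label{integral}
\int_0^\infty\!\!\int_\RR e^{-kt/s-k(x-vt)^2/(tE)}\,dx\,dt=Cs^{3/2}E^{1/2}k^{-2}.
\end{equation}
By the Mecke formula, the probability that such a path exists is at most
\begin{equation}\label{first}
(Cy/k)^{2k},\qquad\text{where } y=s^{3/4}E^{1/4}/z .
\end{equation}

\begin{lemma}\label{count}
W.o.p.\ the following holds for all $z\ge\exp(-N^{40})$, all $|v|\le V^{101}$ and all paths with $|\dot\pi|\le V^{101}$. If the path has duration $s$ and energy $E$ relative to $v$, then the number of its sites with weight above $z$ is at most
\[
C(s^{3/4}E^{1/4}+s)/z+N^C .
\]
In particular this number is at most $N^C(s/z+1)$.
\end{lemma}

\begin{proof}
It suffices to treat integer $v$ and dyadic $z\le1$, $s\ge z$ and $E\ge s$. There are $N^C$ choices for these. Take $k=\lceil Cy+N^{50}\rceil$. If the integral in (\ref{integral}) is replaced by $\fa$ times the sum over sites, the bound gains a term $Cs/(kn\delta)$. This is negligible, since $k$, $1/s$ and $1/E$ are at most $n^{o(1)}$. So (\ref{first}) holds for sites, and is at most $e^{-k}$. Now sum over the first site of weight above $z$; the expected number of candidates is at most $\exp(CN^{40})$.
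\end{proof}

\begin{lemma}\label{restrict}
In the Poisson process above, consider the problem with cutoff $\theta\in[\exp(-N^{40}),\eta]$, stiffness $\kappa\in[1/2,2]$ and no bound on slopes. Fix $p,q$, and let $J=\log(1/\theta)$.
\begin{itemize}
\item[(a)] An optimal path exists. Its energy relative to $v$, and the weight it collects, are at most $Zs$, where $\|Z\|_{7/6}\le CJ^{3/2}$.
\item[(b)] Imposing $|\dot\pi-v|\le V$ lowers the mean value by at most $N^{-3}s$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $W(E)$ be the largest weight collected by a path of relative energy at most $E$. By (\ref{first}), the largest number of weights above $z$ on such a path has $L^{7/4}$ norm at most $C\min(y,y^{8/7})$. Summing over dyadic $z$ gives $\|W(2^js)\|_{7/4}\le C(J+j)2^{j/4}s$. Hence $\Xi=1+\sum_{j\ge0}2^{-j/3}W(2^js)/s$ satisfies $\|\Xi\|_{7/4}\le CJ$, and
\[
W(E)\le C\,\Xi s(1+E/s)^{1/3}\quad\text{for all }E.
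\]
A path which does at least as well as the straight line has $E/4\le W(E)$. So both $E$ and $W(E)$ are at most $Zs$, with $Z=C\Xi^{3/2}$. Such paths can reach only finitely many points of weight above $\theta$, so the supremum is attained.

(b) The event $Z>V^{1/2}$ contributes at most $s\,\EE(Z;Z>V^{1/2})\le CJ^{7/4}V^{-1/12}s$ to the loss. Suppose that $Z\le V^{1/2}$, and put $E=V^{1/2}s$. Delete a collected point $r$ of the optimal path if there is a point $r'$, either an endpoint or a collected point at least as heavy as $r$, such that the slope between $r$ and $r'$ differs from $v$ by more than $V$. The polygon through the remaining points obeys the constraint and has no more energy. So the loss is at most the deleted weight.

Let $U$ be the union of the time intervals between such pairs $r,r'$. An interval of this kind of length $l$ carries relative energy at least $V^2l$. Choosing a subcover with overlap at most two gives $|U|\le\tau:=2E/V^2$.

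List in order the endpoints and the collected points of weight above $z$. Each deleted point with weight in $(z,2z]$ is an end of a link, between consecutive members of this list, which lies in $U$. A link of this kind meets $p$ or $q$ with probability at most $C\tau^{3/2}E^{1/2}z^{-2}$. If there are $2k$ other such links, then $k$ of them are disjoint. Repeat the proof of (\ref{first}) for their $2k$ ends, using $\tau$ in place of $s$ for the $k$ increments along the links. The probability is at most $(Cy_*/k)^{4k}$, where $y_*=(s\tau)^{3/8}E^{1/4}/z$. So the expected number of deleted points with weight in $(z,2z]$ is at most $C\min(y_*,y_*^2)$. Summing over dyadic $z$, the expected deleted weight is at most $CJV^{-7/16}s$. Since $J\le N^{40}$, the result follows.
\end{proof}

For any model, let $G_u$ denote the version in which the weights above $u$ are replaced by $0$. Thus $G_\infty=G$.

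\begin{lemma}\label{couple}
The sites can be coupled with a Poisson process having $\nu(dz)=\fa^{-1}\PP(\omega\in dz)$ as follows. For each parabolic model $P$, each $u\le\infty$ and each admissible pair, $P_u(p,q)$ is within $n^{-1/20}$ in $L^1$ of its Poisson counterpart.
\end{lemma}

\begin{proof}
Tile the plane by congruent rectangles centred at the sites; their diameter is $n^{-1+o(1)}$. Use the Poisson approximation in each rectangle. With probability $1-n^{-2+o(1)}$, the sites of weight above $\exp(-N^{40})$ in the window then correspond to the Poisson points of weight above $\exp(-N^{40})$, with equal weights and in the same rectangles.

The expected number of these points is $n^{o(1)}$. So, with probability at least $1-n^{-1/5}$, there are at most $n^{1/10}$ of them, and each link from one of them to another, or to $p$ or $q$, has duration at least $n^{-1/4}$ and slope at distance at least $n^{-1/4}$ from $\pm V_*$. The admissible sequences of points are then the same in the two problems, and their values differ by at most $n^{-1/2}$. On the remaining event we use H\"older's inequality, since both values have $L^{3/2}$ norm $n^{o(1)}$.
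\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
The first claim is Lemma \ref{restrict}(b). For the second, the point process of sites with weight above $\eta$ in the window converges to the corresponding part of $\Pi$. The value is an a.s.\ continuous function of this finite configuration and of the endpoints. It is bounded in $L^{3/2}$, by comparison with the sum of all these weights.
\end{proof}

Let $P$ be a parabolic model. Let $f_u(s)$ be the mean of the Poisson counterpart of $P_u(\zero,(s,0))$, with no bound on slopes. Shear invariance and the last two lemmas give $0\le f_u(s)\le CN^{60}s$ and
\begin{equation}\label{parmean}
\EE P_u(p,q)=f_u(s)-\kappa sv^2/2+O(N^{-3}s+n^{-1/20})\qquad\text{if }|v|\le V_*-V .
\end{equation}
The upper bound in (\ref{parmean}) holds for all admissible $v$.

\section{Rectangles of equal area}\label{area}

In this section we use the original coordinates. We assume only that $X\ge0$ and $\PP(X>z)\le C_1z^{-2}$, and constants depend on the law only through $C_1$. The results therefore apply uniformly to truncated weights. Write $g(a,b)=\EE T(a,b)$, with $g(0,b)=0$. We regard $T(a,b)$ as the maximal weight of a chain of sites in the rectangle, for the coordinatewise order. Setting a row or a column to zero is then the same as deleting it.

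Suppose $a+b\le m$. Counting weakly increasing sequences of coordinates, we find
\begin{equation}\label{chains}
\PP(\text{some chain contains $k$ weights above $z$})\le\big(Cm/(kz)\big)^{2k}.
\end{equation}
Summing over dyadic $z$ gives $g(a,b)\le Cm\log m$, and
\begin{equation}\label{above}
\EE\max_{\text{chains}}\sum X\,I(X>u)\le Cm\big(1+\log_+(m/u)\big).
\end{equation}
Deleting uniformly chosen rows and columns gives
\begin{equation}\label{delete}
g(a-h,b-h)\ge(1-h/a)(1-h/b)\,g(a,b).
\end{equation}

\begin{lemma}\label{boost}
If $a,b\in[m/\rho,m]$ and $d=\lceil\sqrt{ab}\rceil$, then
\[
|g(a,b)-g(d,d)|\le C|a-b|+Cm^{1/2}\log m,
\]
where $C$ may also depend on $\rho$.
\end{lemma}

\begin{proof}
For a chain in an $a\times b$ rectangle, let $\Gamma$ be the total weight of those of its sites for which another site of the chain, at least as heavy, lies in the same or an adjacent row. We first show that
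\begin{equation}\label{Gamma}
\EE\max_{\text{chains}}\Gamma\le C(a+b).
\end{equation}
Weights up to $1$ contribute at most $a+b$. Suppose that $4k$ of the sites counted in $\Gamma$ have weight above $z$. Then the chain contains $k$ disjoint consecutive pairs among its sites of weight above $z$, each pair lying in equal or adjacent rows. There are at most $(C(a+b)/k)^{3k}$ choices for their positions, and each has probability at most $(C_1z^{-2})^{2k}$. So the expected maximal number of such sites is at most $C(a+b)z^{-4/3}$. Multiplying by $2z$ and summing over dyadic $z\ge1$ proves (\ref{Gamma}). The same bound holds for columns.

Let $I_r$ be the decrease in $T(a,b)$ when the weight at $r$ is set to zero, and put $\mathcal I=\sum_r\EE I_r$. Given an optimal chain, $I_r$ vanishes off the chain and is at most $X(r)$ on it. Deleting a column lowers $T(a,b)$ by at least the largest $I_r$ in that column. Summing over columns and using (\ref{Gamma}),
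\begin{equation}\label{col}
a\,[g(a,b)-g(a-1,b)]\ge\mathcal I-C(a+b).
\end{equation}

Now take an optimal chain in the $a\times(b+1)$ rectangle. For $j\le b$, let $\Gamma_j$ be the weight of its sites in rows $j$ and $j+1$, omitting the heaviest of them. Then $\sum_j\Gamma_j\le2\Gamma$. Let $T_j$ be the passage time with row $j+1$ deleted. Let $T_{ij}$ be the same, except that $X(i,j)$ is replaced by $X(i,j+1)$. Remove from the chain the sites counted in $\Gamma_j$, and move the heaviest site down to row $j$ if necessary. This shows that
\[
T(a,b+1)-\Gamma_j\le T_j+\sum_i(T_{ij}-T_j)_+ .
\]
The arrays defining $T_j$ and $T_{ij}$ are i.i.d.\ and differ only at $(i,j)$. Hence $\EE T_j=g(a,b)$ and $\EE(T_{ij}-T_j)_+\le\EE I_{(i,j)}$. Summing over $j$,
\begin{equation}\label{row}
b\,[g(a,b+1)-g(a,b)]\le\mathcal I+C(a+b).
\end{equation}

From (\ref{col}) and (\ref{row}) we obtain
\[
g(a,b)\ge\frac{b}{a+b}\,g(a,b+1)+\frac{a}{a+b}\,g(a-1,b)-C .
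\]
Let $(a_k,b_k)$ be the Markov chain from $(a,b)$ with these two transitions and probabilities. Then $g(a,b)\ge\EE g(a_k,b_k)-Ck$. The difference $b_k-a_k$ increases by one at each step, and $a_kb_k$ is a martingale with increments bounded by $a+b+k$.

Let $a',b'\in[m/\rho,m]$ satisfy $|a'b'-ab|\le Cm$ and $k:=(b'-a')-(b-a)\ge0$. Then $(a_k,b_k)=(a'-h,b'-h)$ for a random $h$, and $h(a'+b_k)=a'b'-a_kb_k$. The martingale property gives $\EE|h|\le Cm^{1/2}$. By (\ref{delete}) and monotonicity,
\[
g(a,b)\ge g(a',b')-Ck-Cm^{1/2}\log m .
\]
Apply this in both directions between $(a,b)$ and $(d,d)$, using $g(a,b)=g(b,a)$.
\end{proof}

\section{The contribution of the small weights}\label{small}

We return to the rescaled coordinates, and $G$ is any model. Let $\cF_u$ be the $\sigma$-field generated by the positions and values of the weights above $u$.

\begin{lemma}\label{conc}
Fix an admissible pair $p,q$ and $u\in[\eta^2,1]$. W.o.p.,
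\[
|G(p,q)-\EE(G(p,q)\mid\cF_u)|+|G_u(p,q)-\EE G_u(p,q)|\le N^C\sqrt{u(s+u)} .
\]
Also $\|G(p,q)\|_{3/2}\le\exp(CN^{40})$, and w.o.p.\ $|G_u(p,q)|\le N^C(s+u)$ for all admissible pairs.
\end{lemma}

\begin{proof}
For a time slab of length $u$, let $Q$ be the largest amount that an admissible path can collect in it from weights at most $u$. We claim that $Q\le N^Cu$ w.o.p.\ and that $\|Q\|_2\le\exp(CN^{40})$.

For a parabolic model, apply Lemma \ref{count} on each of the $O(N^{40})$ dyadic scales; for the moment bound, count all sites of weight above $\theta$. For the lattice model, a path in the slab lies in a square of side $m=O(nu)$ in the original coordinates. By (\ref{chains}), with probability $1-n^{-10}$ every chain in every such square has at most $C(m/z+\log n)$ weights above $z$, for every $z\ge1$. Hence $Q\le Cu\sigma^{-1}\log n\le N^Cu$. On the remaining event $Q\le Cnu^2$. This proves the claim, and the last two assertions follow.

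Cut time into slabs of length $u$. In each slab with $Q>N^Cu$, set to zero all the weights which are at most $u$. W.o.p.\ nothing changes, and the expected change in the passage time is at most $\exp(-cN^{50})$. Given $\cF_u$, the modified passage time is a function of at most $s/u+2$ independent slabs, each of which can alter it by at most $N^Cu$. Apply McDiarmid's inequality, and use Markov's inequality for the change in the conditional mean. The same argument without conditioning applies to $G_u$.
\end{proof}

\begin{proposition}\label{homog}
For each $u\in[\eta^2,\eta^{1/4}]$ there is a number $\mu_u$ such that, w.o.p., all admissible pairs of points satisfy
\begin{align}
G_u(p,q)&\le\mu_us-\tfrac12(\kappa-\epsilon)sv^2+Cs+N^Cu,\label{U}\\
G_u(p,q)&\ge\mu_us-\tfrac12\kappa sv^2-Cs-N^Cu\qquad\text{if }|v|\le\min(V_*/2,4V),\label{L}\\
G_u(p,q)&\ge\mu_us-Csv^2-Cs-N^Cu .\label{LL}
\end{align}
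\end{proposition}

\begin{proof}
Let $\mathcal N$ be a rectangular sublattice of the sites, with both spacings in $[u/2,u]$. Lemma \ref{conc} holds w.o.p.\ for all pairs in $\mathcal N$. For any point $p$, choose $p^-,p^+\in\mathcal N$ within spatial distance $u$ of $p$, and between $u$ and $2u$ earlier and later than $p$ respectively. Concatenation gives
\begin{equation}\label{sandwich}
G_u(p^+,q^-)-4u\le G_u(p,q)\le G_u(p^-,q^+)+4u,
\end{equation}
where the first inequality requires $p^+,q^-$ to be admissible.

\emph{Slope zero.} We use a reflection argument, as in \cite{Al}. Let $s_0$ be a multiple of the time spacing of $\mathcal N$, of order $N^{C'}u$ with $C'$ large. Let $\mu_us_0$ be the maximum of $\EE G_u(\zero,q)$ over sites $q$ at time $s_0$, so that $0\le\mu_u\le N^C$. Alternating a maximising step with its reflection gives $\EE G_u(\zero,(s,0))\ge\mu_u(s-2s_0)$. Conversely, by (\ref{sandwich}), w.o.p.\ every piece of path of duration at most $s_0-4u$ has $G_u$-value at most $\mu_us_0+N^C\sqrt{us_0}$. Cutting into such pieces, we conclude that
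\begin{equation}\label{linear}
|\EE G_u(\zero,(s,0))-\mu_us|\le s+N^Cu\qquad\text{for all }s .
\end{equation}

\emph{Means for other slopes.} For a parabolic model, (\ref{parmean}) and (\ref{linear}) give the mean version of (\ref{U}), and that of (\ref{L}) for $|v|\le V_*-V$. They also give $\mu_u\le CN^{60}$.

For the lattice model, (\ref{above}) and (\ref{linear}) with $s=1$ give
\begin{equation}\label{M}
|\mu_u-\delta^{-2}|\le M:=CN^{20}/\sigma .
\end{equation}
A pair of sites spans a rectangle with sides $ns(1\pm\delta v)+1$. If $\delta|v|\le15/17$, then Lemma \ref{boost} with $\rho=16$ gives, for every $u\le\infty$,
\begin{equation}\label{latmean}
\EE G_u(p,q)=\EE G_u(\zero,(s',0))+O(\sigma s|v|+n^{-1/3}),\qquad s'=s\sqrt{1-\delta^2v^2}.
\end{equation}
Now use (\ref{linear}), (\ref{M}) and $1-w/2-w^2/2\le\sqrt{1-w}\le1-w/2$. Since $\sigma$, $M\delta^2$ and $\delta^2V^2$ are all $o(\epsilon)$, we get the mean versions of (\ref{U}) and (\ref{LL}) in this range, and of (\ref{L}) for $|v|\le5V$.

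If $\delta|v|>15/17$, the rectangle fits inside one of sides about $2ns$ and $ns/8$. So Lemma \ref{boost} bounds the mean by $\mu_us/2+Cs/\sigma+N^Cu$. This implies the mean version of (\ref{U}), because $v^2\le\delta^{-2}$ and $M=o(\epsilon v^2)$.

\emph{All pairs.} For $s\le N^Cu$ the assertions follow from Lemma \ref{conc} on increasing the exponent in the error term. For larger $s$, the replacements in (\ref{sandwich}) change $v$ by at most $1$ and $sv^2$ by at most $N^Cu$. The mean bounds, (\ref{sandwich}) and Lemma \ref{conc} then give (\ref{U}) and (\ref{L}), and give (\ref{LL}) for $|v|\le V_*/2$. For $|v|>V_*/2$ we have $\mu_u\le Cv^2$, and the straight line gives (\ref{LL}).
\end{proof}

We also need a more precise estimate for the mean without truncation. Let $B(\ell,v)$ be the set of sites $q=(s,x)$ with $\ell\le s\le2\ell$ and $|x-vs|\le\ell$.

\begin{proposition}\label{mean}
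Suppose $\kappa=1$, $\eta\le\ell\le\eta^{1/2}$ and $|v|\le N^{19}$. The average over $q\in B(\ell,v)$ of
\[
\EE G(\zero,q)/s+x^2/(2s^2)
\]
is within $CN^{-3}$ of a number which does not depend on $v$.
\end{proposition}

\begin{proof}
The numbers of sites of $B(\ell,v)$ on different time levels differ by at most one, so we may take $s$ to be uniform over these levels. For a parabolic model the claim follows from (\ref{parmean}).

For the lattice model put $h(s)=\EE G(\zero,(s,0))-\delta^{-2}s$. Rounding $s$ to a multiple of $1/n$ has a negligible effect. By (\ref{above}), and (\ref{linear}) and (\ref{M}) with $u=\eta^2$, we have $|h(s)|\le CMs+N^C\eta^2$. Since $h$ is superadditive, $h(s)+CMs$ is non-decreasing up to an error $N^C\eta^2$. By (\ref{latmean}),
\[
\EE G(\zero,q)+x^2/(2s)=\delta^{-2}s+h(s')+O(N^{-3}s),
\]
where $s-\tau\le s'\le s$ and $\tau=\delta\ell$. The approximate monotonicity gives
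\[
|h(s)-h(s')|\le h(s)-h(s-\tau)+CM\tau .
\]
The average of the right side over $s\in[\ell,2\ell]$ telescopes to $O(M\tau)=o(N^{-3}\ell)$. So we may replace $h(s')$ by $h(s)$, which does not involve $v$.
\end{proof}

\section{Comparison of models}\label{comp}

We now prove Proposition \ref{propB}. Write $P=P_N$ and $\xi=N^{-33}$. Let $P^+$ be the parabolic model with cutoff $\eta$, stiffness $1-\xi$ and the same slope bound as $G$. Let $P^-$ have cutoff $\eta$, stiffness $1+\xi$ and slope bound $4V$. Then $P^-\le P\le P^+$. Lemmas \ref{restrict} and \ref{couple}, with $J=N^{20}$, give
\begin{equation}\label{slack}
\EE|P^+-P-\xi sv^2/2|+\EE|P-P^--\xi sv^2/2|\le CN^{-3}s
\end{equation}
for pairs with $s\ge\eta$ and $|v|\le V$.

We consider two pairs of models,
\[
(A,H)=(G,P^+)\qquad\text{and}\qquad(A,H)=(P^-,G),
\]
and seek upper bounds on $D=A-H$. In each case a path admissible for $A$ is admissible for $H$, and both models count every weight above $\eta$.

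Let $R=\lceil N^{C_2}\rceil$, where the constant $C_2$ is much larger than the exponents in the preceding sections. Fix a grid of times with spacing $R\eta$ which contains the time of no site. Let $p_0,q_0$ be a pair of sites, admissible for $A$, with duration $L$. Let $\gamma$ be a measurably chosen optimal path for $A(p_0,q_0)$. Let $\cE$ be the energy of the polygon through its endpoints, its sites of weight above $R\eta$, and its points at grid times.

\subsection{A first comparison}

\begin{lemma}\label{band}
There is a constant $K\ge2$ with the following property. If $\eta\le u\le\eta^{1/2}$ and $L\ge R^Ku$, then w.o.p.\ the weights in $(u/R,Ru]$ collected by $\gamma$ sum to at most $NL+2\cE/V$.
\end{lemma}

\begin{proof}
Let $S_r$ be the sum of the collected weights in $(R^{-r}u,R^ru]$. Lemma \ref{count} gives $S_K\le N^CL$, with an exponent independent of $K$. It is therefore enough to show that, for $1\le r<K$,
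\begin{equation}\label{bandrec}
S_r\le S_{r+1}/N+NL/2+\cE/V .
\end{equation}

Cut $\gamma$ at its sites of weight above $R^{r+1}u$. By Lemma \ref{count} there are at most $N^CL/(R^{r+1}u)$ pieces. Consider a piece of duration $s$ and slope $v$ which contributes $S'$ to $S_{r+1}$. Suppose the polygon through its ends and its sites of weight above $R^{-r}u$ has $j$ links, and energy $E$ relative to $v$. Put $u'=R^{-r-1}u$. Applying (\ref{U}) to each link, the value of the piece is at most
\[
\mu_{u'}s-\tfrac12(\kappa-\epsilon)(sv^2+E)+Cs+jN^Cu'+S' .
\]
The piece is optimal between its ends, so its value is bounded below by (\ref{L}) and (\ref{LL}) at level $u'$. Since $\epsilon V^2\le1$, it follows that
\[
E\le C\big(S'+jN^Cu'+s+sv^2I(|v|>V)\big).
\]

Apply Lemma \ref{count} to the polygon, on $O(\log N)$ dyadic scales. The contribution of the piece to $S_r$ is at most $C(\log N)(s^{3/4}E^{1/4}+s)+N^CR^ru$. By Young's inequality this is at most
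\[
(S'+jN^Cu')/N+N^{1/2}s+sv^2/V+N^CR^ru .
\]
Now sum over the pieces. We have $\sum sv^2\le\cE$, and $\sum j\le N^CL/(R^{-r}u)$ by Lemma \ref{count}. By the choice of $R$, the terms containing $N^C$ add up to at most $L$. This proves (\ref{bandrec}).
\end{proof}

Let $\mu$ be the number $\mu_\eta$ of Proposition \ref{homog} for the model $G$.

\begin{lemma}\label{crude}
If $L\ge R^K\eta$, then w.o.p.
\[
D(p_0,q_0)\le(\pm\mu+2N)L-\xi\cE/4,
\]
with the sign $+$ for $(G,P^+)$ and $-$ for $(P^-,G)$.
\end{lemma}

\begin{proof}
The polygon defining $\cE$ has at most $N^CL/(R\eta)$ links. The value of $\gamma$ is at most the sum of three terms: $A_\eta$ summed over the links, the weights on $\gamma$ in $(\eta,R\eta]$, and those above $R\eta$. On the other hand, $H(p_0,q_0)$ is at least the sum of $H_\eta$ over the links and the same weights above $R\eta$.

On each link $P^\pm_\eta=-\frac12(1\mp\xi)sv^2$. We bound $G_\eta$ by (\ref{U}) for the first pair, and by (\ref{L}) for the second, where $|v|\le4V$. In both cases the sum of $A_\eta-H_\eta$ over the links is at most $\pm\mu L+CL-\frac12(\xi-\epsilon)\cE$. Add the bound of Lemma \ref{band} with $u=\eta$.
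\end{proof}

\subsection{Narrowing the gap}

Say that $(b^-,b^+)$ is \emph{valid from scale $\ell$ with error $\varepsilon$} if
\begin{equation}\label{valid}
\PP(G-P^+>b^+s)\le\varepsilon\qquad\text{and}\qquad\PP(P^--G>-b^-s)\le\varepsilon .
\end{equation}
These are required for each pair of sites with $s\ge\ell$ which is admissible for $G$ and for $P^-$ respectively. We put $b=b^+$ for the first pair of models and $b=-b^-$ for the second, so that both conditions read $\PP(D>bs)\le\varepsilon$.

\begin{lemma}\label{step}
Let $\ell\le\eta^{2/3}$ be a multiple of $R\eta$. Suppose $(b^-,b^+)$ is valid from scale $\ell$ with error $\varepsilon\le\exp(-N^{45})$, where $b^\pm\in[\mu-2N,\mu+2N]$ and $\Delta:=b^+-b^-\ge1/N$. Then one of $b^\pm$ can be moved towards the other by $N^{-17}\Delta$, so that the new pair is valid from scale $R^K\ell$ with error
\[
\varepsilon'=\eta^{-C}\big(\varepsilon+\exp(-cN^{50})\big).
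\]
\end{lemma}

\begin{proof}
\emph{Step 1: one of the bounds is not sharp for a typical link.}
We claim that, for one of the two pairs of models, the following holds for every $|v|\le N^{19}$. If $q=(s,x)$ is uniform in $B(\ell,v)$ and independent of the weights, then
\begin{equation}\label{typical}
\PP\big(D(\zero,q)\le(b-\Delta/8)s\big)\ge1/4 .
\end{equation}
Put $Z=(G-P)(\zero,q)/s$ and $w=\xi v^2/2$. By Proposition \ref{mean}, applied to $G$ and to $P$, $\EE Z$ is within $CN^{-3}$ of a number $d$ independent of $v$. Suppose that $d\le(b^-+b^+)/2$; the other case is symmetric and leads to the second pair.

The slope of $\zero,q$ is within $1$ of $v$. So (\ref{slack}), (\ref{valid}) and the moment bound in Lemma \ref{conc} give $\EE(b^--w-Z)_+\le CN^{-3}$. Hence
\[
\EE(Z-b^-+w)_+\le\tfrac12(\Delta+2w)+CN^{-3}.
\]
By Markov's inequality, $Z\le b^++w-\Delta/4$ with probability at least $1/3-o(1)$. A second use of (\ref{slack}) gives (\ref{typical}) for $(G,P^+)$.

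\emph{Step 2: conditioning on the largest weights.}
Fix the pair of models from Step 1, and sites $p_0,q_0$ with $L\ge R^K\ell$. Call a site \emph{frozen} if its weight exceeds $R\ell$, and let $\cF=\cF_{R\ell}$. Let $\Omega$ be the event that all of the following hold:
\begin{itemize}
\item the conclusions of Lemmas \ref{count} and \ref{crude}, of Lemma \ref{band} with $u=\ell$, and of Proposition \ref{homog} for $A$ with $u=\ell/R$;
\item $|D(p_0,q_0)-\EE(D(p_0,q_0)\mid\cF)|\le N^{-20}L$;
\item $D(p,q)\le bs$ for all admissible pairs with $s\ge\ell$ in which each of $p,q$ is $p_0$, $q_0$ or a site of weight above $\ell$.
\end{itemize}
The second condition holds w.o.p.\ by Lemma \ref{conc}. The third fails with probability at most $\eta^{-C}\varepsilon$, by a union bound, since $D(p,q)$ does not involve the weights at $p$ and $q$. Thus $\PP(\Omega^c\mid\cF)\le\eta$, outside an event of probability at most $\varepsilon'/2$. Fix such a frozen configuration. In the rest of the proof probabilities are conditional on it.

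It suffices to show that
\begin{equation}\label{goal}
\PP\big(D(p_0,q_0)\le(b-cN^{-16}\Delta)L\big)\ge cN^{-16}.
\end{equation}
Indeed, this event then meets $\Omega$, and the second condition gives $D(p_0,q_0)\le(b-N^{-17}\Delta)L$ throughout $\Omega$.

If $\PP(\cE>N^{35}L)\ge1/100$, then (\ref{goal}) follows from Lemma \ref{crude}, because $\xi N^{35}/4$ is much larger than $4N$. So assume the contrary. Divide the time between $p_0$ and $q_0$ into slabs of length $5\ell$ bounded by grid times, ignoring the remainders at the two ends. Call a slab \emph{regular} if:
\begin{itemize}
\item[(i)] the slope between the points where $\gamma$ enters and leaves it is at most $N^{19}$ in absolute value;
\item[(ii)] it has no frozen site within spatial distance $10V^{100}\ell$ of the entry point;
\item[(iii)] the weights above $\ell/R$ collected by $\gamma$ in it sum to at most $N^2\ell$.
\end{itemize}
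On $\Omega\cap\{\cE\le N^{35}L\}$ only a fraction $o(1)$ of the slabs is irregular. For (i) this follows from the bound on $\cE$. For (ii), choose an offending site from every other offending slab; these lie on a path with slopes at most $V^{101}$, so there are at most $N^CL/(R\ell)$ of them. For (iii), given (ii), use Lemma \ref{band}. Hence, if $\rho_j$ is the probability that slab $j$ is irregular, the average of the $\rho_j$ is at most $1/50$.

\emph{Step 3: forcing the path through a typical link.}
Put $z=4N^2\ell$. Call a slab \emph{good} if $\gamma$ passes through two sites $p,q$ in it, with weights in $(z,2z]$, such that $s\ge\ell$ and $D(p,q)\le(b-\Delta/8)s$. We also require that the times of $p$ and $q$ are at least $\ell$ from the ends of the slab.

Fix slab $j$, starting at time $t_j$. Obtain $\tilde\omega$ from the weight configuration $\omega$ by resampling the unfrozen sites of this slab. Let $\tilde\gamma$ be the optimal path for $\tilde\omega$. Suppose the slab is regular for $\tilde\omega$, and that $\tilde\gamma$ enters it at $r$ and leaves it at $r'$, with slope $v$ between these points. Choose a site $p$ uniformly among those with time in $[t_j+\ell,t_j+2\ell]$ and within spatial distance $\ell$ of the segment $rr'$. Choose $q-p$ uniformly in $B(\ell,v)$.

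By (ii), no frozen site lies on an admissible path from $p$ to $q$. Given $\tilde\omega$, $p$ and $q$, the weights of $\omega$ which determine $D(p,q)$ are therefore i.i.d., conditioned to be at most $R\ell$. This conditioning is on an event of probability $1-O(N^C/R^2)$. So by (\ref{typical}), the inequality $D(p,q)\le(b-\Delta/8)s$ holds for $\omega$ with probability at least $1/5$.

Let $\Omega_j$ be the event that this inequality holds, that the slab is regular for both $\omega$ and $\tilde\omega$, and that both configurations belong to $\Omega$. Then $\PP(\Omega_j)\ge(1-\rho_j)/5-\rho_j-2\eta$. The average of $\PP(\Omega_j)$ over $j$ is thus at least $1/6$.

Write $Y=A(p_0,q_0)$ and $u=\ell/R$. On $\Omega_j$, Proposition \ref{homog} shows that in both configurations
\[
A_u=\mu_us-\kappa sv^2/2+O(\ell)
\]
for all pairs of duration at most $5\ell$ and slope at most $V$ in absolute value. Follow $\gamma$ outside the slab, and use the weights of $\tilde\omega$ up to $u$ inside it. By (iii) for $\omega$, this gives
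\[
Y(\tilde\omega)\ge Y(\omega)-N^2\ell-C\ell .
\]
Next follow $\tilde\gamma$ outside the slab, and go through $r,p,q,r'$ inside it, using the weights of $\omega$ up to $u$. The polygon $rpqr'$ has energy $O(\ell)$ relative to $v$. By (iii) for $\tilde\omega$, we get a path through $p$ and $q$ whose $\omega$-value, without the weights at $p$ and $q$, is at least
\[
Y(\tilde\omega)-N^2\ell-C\ell\ge Y(\omega)-3N^2\ell .
\]

Obtain $\omega^+$ from $\omega$ by redrawing the weights at $p$ and $q$, conditioned to lie in $(z,2z]$. The path just constructed now has value at least $Y(\omega)-3N^2\ell+\omega_p^++\omega_q^+$. A path which misses $p$ or $q$ has value at most $Y(\omega)+\max(\omega_p^+,\omega_q^+)$, which is smaller. So every optimal path for $\omega^+$ contains both sites. Since $D(p,q)$ is unchanged, on $\Omega_j$ the slab is good for $\omega^+$.

\emph{Step 4: counting good slabs.}
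Given $\tilde\omega$ with the slab regular, the law of $\omega^+$ has a density $\Phi$ with respect to that of $\omega$. Each pair $p,q$ is chosen with probability at most $C\fa^2/\ell^4$. Each unfrozen weight lies in $(z,2z]$ with probability of order $\fa/z^2$. Hence $\Phi\le C(z/\ell)^4\chi^2$, where $\chi$ counts the weights in $(z,2z]$ in a region of area $O(\ell^2)$. The variable $\chi$ is binomial with mean at most $1$, so $\EE(\Phi^2\mid\tilde\omega)\le CN^{16}$. By Cauchy--Schwarz,
\[
\PP(\text{slab $j$ is good})\ge cN^{-16}\,\PP(\Omega_j)^2 .
\]
Averaging over $j$, we see that with probability at least $cN^{-16}$ there are at least $cN^{-16}L/\ell$ good slabs.

Cut $\gamma$ at one pair $p,q$ from each good slab. Then $A(p_0,q_0)$ equals the sum of $A$ over the pieces plus the weights at the cuts, and $H(p_0,q_0)$ is at least the corresponding sum for $H$. So $D(p_0,q_0)$ is at most the sum of $D$ over the pieces. All pieces have duration at least $\ell$. On $\Omega$ each satisfies $D\le bs$, and each chosen pair improves on this by at least $\Delta\ell/8$. This proves (\ref{goal}).
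\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
By Lemma \ref{crude}, the pair $(\mu-2N,\mu+2N)$ is valid from scale $R^K\eta$ with error $\exp(-cN^{50})$. Apply Lemma \ref{step} until $\Delta<1/N$, which takes at most $N^{18}$ steps. Throughout, the scale is at most $\eta\exp(CN^{18}\log N)\le\eta^{2/3}$, and the error is at most $\exp(CN^{38}-cN^{50})$. So the hypotheses of the lemma remain satisfied.

At the end, for each pair of sites in the proposition, w.o.p.
\[
P^-+b^-s\le G\le P^++b^+s,\qquad\text{with } b^+-b^-<1/N .
\]
Since $|v|\le N$, (\ref{slack}) gives $\EE(P^+-P^-)\le CN^{-3}$. The exceptional event is negligible in $L^1$, by the moment bound in Lemma \ref{conc}. Take $b=b^+$.
\end{proof}

\section{Other critical cases}\label{other}

Our results are restricted to two dimensions and to the tails (\ref{tail}). We have not treated a general slowly varying factor, the critical index $d$ in dimension $d\ge3$, or convergence of the optimal paths. The constant $\lambda$ is characterised by Theorem \ref{thmA}, but we have no closed form for it. The centring in (\ref{limitlaw}) is by the exact mean, and our estimates do not allow it to be replaced by $4n\beta_n^3$.

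\end{document}
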